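\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{propx}[thmx]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarkA}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Fundamental groups of monotone Lagrangians in flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cluster algebras produce infinitely many monotone Lagrangian tori in flag manifolds. We study the other topological types that occur. Fix integers $g$ and $s$. We prove that every flag manifold $G/P$ of sufficiently large rank contains, for \emph{every} group $\Gamma$ with $g$ generators and $s$ relators, a monotone Lagrangian with fundamental group $\Gamma\times\Z$. The bound on the rank does not depend on the lengths of the relators. Similarly, every smooth cubic hypersurface of large dimension contains a non-displaceable monotone Lagrangian with fundamental group $\Gamma$. Thus one such manifold contains monotone Lagrangians of infinitely many homotopy types, and no algorithm recognizes their fundamental groups. The proof rests on a general criterion for transferring all closed exact Maslov zero Lagrangians of a Weinstein domain to a single Fano manifold.
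\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

A basic problem in symplectic topology is to classify the monotone Lagrangian submanifolds of a given Fano manifold. Most of the progress concerns tori. Vianna \cite{Via} found infinitely many monotone tori in $\CP^2$, and Auroux \cite{Aur} did the same in $\R^6$. Cho--Kim--Kim--Park \cite{CKKP} used toric degenerations coming from cluster algebras to obtain infinitely many monotone tori in the flag manifolds $G/B$, apart from five types of small rank. Further infinite families are constructed in \cite{QL}, and a classification of the monotone tori in $\CP^2$ is given in \cite{Tori}. In each of these families the topology is fixed and only the embedding varies.

A classification must first decide which manifolds occur at all, and here monotonicity is known to be restrictive. In $\CP^n$ the minimal Maslov number is at most $n+1$, and equality determines the homotopy type, see \cite{Sei, BC, KS}. Damian \cite{Dam} found constraints on displaceable monotone Lagrangians. On the constructive side, the method of Audin--Lalonde--Polterovich \cite{ALP} gives many monotone Lagrangians in $\C^n$, see \cite{EK}. It does not pass directly to a closed manifold. There the monotonicity constant is prescribed, so a Lagrangian cannot be shrunk into a Darboux chart.

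The works closest to ours are the following. Oakley--Usher \cite{OU} and Oganesyan \cite{Oga} constructed monotone Lagrangians in projective spaces, in the latter case with rich topology, including non-trivial Massey products. Keating \cite{Kea} constructed families of monotone Lagrangians of various diffeomorphism types in affine Brieskorn--Pham hypersurfaces. Lazarev \cite{Laz} constructed Weinstein domains containing many closed exact Lagrangians with different topology. In the projective examples, more complicated Lagrangians are obtained by raising the dimension. This leaves open how complicated the monotone Lagrangians of \emph{one} closed Fano manifold can be.

We show that, for flag manifolds of large rank and for Fano hypersurfaces of large dimension, they are as complicated as finite group presentations.

\subsection{Main results}

In the first half of the paper we transfer Lagrangians from Weinstein domains to Fano manifolds. A Liouville domain is \emph{graded} if its canonical bundle is trivialized. A closed connected Lagrangian in it is \emph{admissible} if it is exact and its Maslov class vanishes. The first step shows that affine cubics are universal, up to a sphere factor.

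\begin{propx}[Proposition~\ref{prop_cubic}]\label{propA}
Let $F$ be a graded Weinstein domain whose tangent bundle is stably trivial. There is an integer $r(F)$ with the following property. Let $q$ be a nondegenerate quadratic form in $b\ge0$ variables and let $K\subset F$ be admissible. Then there is a polynomial $C$ of degree at most three in $r(F)$ variables such that the hypersurface $\{C(x)+q(w)=0\}$ is smooth and contains an admissible Lagrangian diffeomorphic to the product of $K$ with a sphere.
\end{propx}

The point is that $r(F)$ does not depend on $K$. A line bundle has a \emph{cubic chart of rank $r$} if every function $C(x)+q(w)$, with $C$ of degree at most three in $r$ variables, is a limit of its rescaled sections near a point, see Definition~\ref{def_chart}. This condition is elementary to check.

\begin{thmx}[Theorem~\ref{thm_criterion}]\label{thmB}
Let $F$ be as in Proposition~\ref{propA}, of dimension $2m$. Let $X$ be a Fano manifold of complex dimension $n$ and let $A$ be a very ample line bundle such that $K_X^{-1}\otimes A^{-1}$ is ample. Suppose that $A$ has a cubic chart of rank $r(F)$. Then, for every admissible $K\subset F$,
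\begin{enumerate}
\item each smooth divisor $D\in|A|$ contains a monotone Lagrangian diffeomorphic to $K\times S^{n-m-1}$, and
\item $X$ contains a monotone Lagrangian diffeomorphic to $K\times S^{n-m-1}\times S^1$.
\end{enumerate}
\end{thmx}

In the second half we check the hypothesis for flag manifolds and hypersurfaces, and we apply the criterion to a domain with infinitely many admissible Lagrangians.

\begin{propx}[Proposition~\ref{prop_groups}]\label{propC}
For all $g,s\ge1$ there is a graded Weinstein domain of dimension $12$, with stably trivial tangent bundle, in which every group with $g$ generators and $s$ relators is the fundamental group of an admissible Lagrangian.
\end{propx}

Combining these statements gives our main result.

\begin{thmx}[Theorem~\ref{thm_main}]\label{thmD}
For all $g,s\ge1$ there is an integer $N=N(g,s)$ such that the following hold for every group $\Gamma$ with $g$ generators and $s$ relators.
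\begin{enumerate}
\item Let $G$ be a simple complex algebraic group of rank at least $N$ and $P$ a proper parabolic subgroup. Then $G/P$ contains a monotone Lagrangian with fundamental group $\Gamma\times\Z$.
\item Every smooth hypersurface in $\CP^{n+1}$ of degree $d$, with $n\ge N$ and $3\le d\le n+1$, contains a monotone Lagrangian $L$ with fundamental group $\Gamma$. If $d\le n/2+1$, then $HF(L,L;\Z/2)\cong H^*(L;\Z/2)$, and so $L$ is non-displaceable.
\end{enumerate}
\end{thmx}

Part (1) covers projective spaces, quadrics, Grassmannians and the manifolds $G/B$ of \cite{CKKP}. The case $g=s=1$ already gives infinitely many monotone Lagrangians in each of them, in large rank, no two of which are homotopy equivalent. For suitable $g$ and $s$, the Adian--Rabin theorem shows that their fundamental groups cannot be recognized by any algorithm, see Corollary~\ref{cor_undecidable}.

Three devices in the proof are classical. One lowers the degree of equations by adding variables, as in \cite{BCW}. Another replaces a complete intersection $\{p_i=0\}$ by the function $\sum y_ip_i$, as in \cite{Orl}. The third is Biran's circle bundle construction \cite{Bir}. What we add is a way of combining them in which the size of the Lagrangian plays no role. The Lagrangian is exact in a small piece of a divisor, where it can be shrunk freely, and the prescribed area is carried by the circle factor alone. For Proposition~\ref{propC} we fiber Lagrangians over curves, a standard method which is also used in \cite{Kea}.

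\begin{remarkA}
We give no explicit bound for $N(g,s)$, and we do not remove its dependence on $g$ and $s$. We make no claim about the Floer cohomology of the Lagrangians in Theorem~\ref{thmD}(1). The classification of monotone \emph{tori} in higher dimensions is not addressed here.
\end{remarkA}

\section{Stein domains and admissible Lagrangians}\label{sec_stein}

This section fixes conventions and collects three ways of moving admissible Lagrangians. Our reference is \cite{CE}.

\subsection{Conventions}

A Fano manifold $X$ always carries a K\"ahler form $\omega$ in the class $c_1(X)$. By Moser's theorem, any two such forms are symplectomorphic, and so are any two smooth Fano members of a linear system. A closed connected Lagrangian $L\subset X$ is \emph{monotone} if $\mu_L=2\omega$ on $\pi_2(X,L)$, where $\mu_L$ is the Maslov index. Fano manifolds are simply connected.

A \emph{Stein domain} is a compact complex manifold with boundary, possibly disconnected, together with a strictly plurisubharmonic function $\varphi$ whose maximal level set is regular and equals the boundary. It is a Liouville domain with Liouville form $-d^c\varphi$.

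Let $f=(f_1,\dots,f_k)$ be a holomorphic map on an open subset of $\C^a$ with $df$ surjective along $\{f=0\}$. We grade $\{f=0\}$ by the \emph{residue form} $\Omega$, defined by
\[
df_1\wedge\dots\wedge df_k\wedge\Omega=dz_1\wedge\dots\wedge dz_a .
\]

\begin{definition}
Let $(W,\lambda)$ and $(W',\lambda')$ be graded Liouville domains of the same dimension. We write $W\preceq W'$ if there is an embedding $\iota\colon W\to W'$ such that $\iota^*\lambda'-c\lambda$ is exact for some $c>0$, and $\iota$ preserves the homotopy class of the grading. We say that $W$ \emph{carries} a manifold $K$ if it contains an admissible Lagrangian diffeomorphic to $K$.
\end{definition}

The relation $\preceq$ is transitive. If $W\preceq W'$ and $W$ carries $K$, then so does $W'$.

\subsection{Deformations}

\begin{lemma}\label{lem_family}
If $W_\tau$, $\tau\in[0,1]$, is a smooth family of graded Liouville domains, then $W_0\preceq W_1$.
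\end{lemma}

\begin{proof}
By \cite[Proposition 11.8]{CE}, the completions are related by an isotopy of exact symplectomorphisms. The backward Liouville flow then moves the image of $W_0$ into $W_1$.
\end{proof}

\begin{lemma}\label{lem_potential}
Let $(W,\varphi)$ be a graded Stein domain and $\psi$ a strictly plurisubharmonic function on $W$. Let $W'\subset\operatorname{Int}W$ be a Stein domain for $\psi$, of the same dimension and with the induced grading. Then $W'\preceq W$.
\end{lemma}

\begin{proof}
Choose $c$ with $\max_{W'}\varphi<c<\varphi(\partial W)$ and put $\varphi_1=M(\varphi-c)+\min_W\psi-1$. For large $M$, a regularized maximum $\chi$ of $\psi$ and $\varphi_1$ is strictly plurisubharmonic, equals $\psi$ near $W'$, and equals $\varphi_1$ near $\partial W$. Thus $W'$ is a Liouville subdomain of $(W,-d^c\chi)$. Now apply Lemma~\ref{lem_family} to the segment from $\chi$ to $\varphi_1$, which is constant near $\partial W$.
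\end{proof}

\begin{lemma}\label{lem_equation}
Let $f$ be a holomorphic map from an open subset $U\subset\C^a$ to $\C^k$, and let $\psi$ be strictly plurisubharmonic on $U$. Let $W\subset\{f=0\}$ be a Stein domain for $\psi$ of dimension $a-k$, along which $df$ is surjective. If $f'$ is holomorphic and sufficiently close to $f$ on a neighborhood of $W$, then $\{f'=0\}$ contains a Stein domain $W'$ for $\psi$, close to $W$, with $W\preceq W'$.
\end{lemma}

\begin{proof}
Surjectivity of $df$ and regularity of the boundary level are open conditions on the compact set $W$. So the maps $(1-\tau)f+\tau f'$ cut out a smooth family of Stein domains near $W$, graded by their residue forms. Lemma~\ref{lem_family} applies.
\end{proof}

Let $Z\subset\C^a$ be cut out by polynomials whose differentials are independent along $Z$. We say that $Z$ \emph{carries} $K$ if some regular sublevel set of an exhausting strictly plurisubharmonic function on $Z$ does. By Lemma~\ref{lem_potential}, this does not depend on the function. In particular, the property is preserved by isomorphisms which preserve the residue form up to a constant.

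\section{Weinstein domains and affine cubics}\label{sec_cubic}

We now prove Proposition~\ref{propA}. Throughout this section, $F$ is a graded Weinstein domain of dimension $2m$ whose tangent bundle is stably trivial as a complex vector bundle.

\subsection{Intersections of quadrics}

\begin{lemma}\label{lem_quadrics}
There are polynomials $p_1,\dots,p_k$ of degree at most two on $\C^a$, with $k\ge2$ and $a-k=m$, such that $dp$ is surjective along $Z=\{p=0\}$ and $Z$ carries every admissible Lagrangian of $F$.
\end{lemma}

\begin{proof}
Every Weinstein domain is Weinstein homotopic to a Stein domain \cite[Chapter 13]{CE}. So $F\preceq V_0$ for a Stein domain $(V_0,\varphi)$ with stably trivial tangent bundle. Let $V$ be the interior of a slight enlargement of $V_0$. It is a Stein manifold, and we embed it properly in some $\C^a$. Its normal bundle is stably trivial. After increasing $a$, we may assume that it is trivial and has rank $k\ge2$.

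Choose a continuous frame of the conormal bundle. It induces a trivialization of the canonical bundle of $V$. Multiplying one frame vector by a function $V\to\C^*$, we arrange that this is the given grading. By the Oka--Grauert principle, the frame is homotopic to a holomorphic one. By Cartan's Theorem B, the holomorphic frame has the form $df_1,\dots,df_k$ for entire functions $f_i$ vanishing on $V$. See \cite{For} for these theorems. Then $V$ is open and closed in $\{f=0\}$, and its grading is given by the residue form.

Let $B_R$ be the closed ball of a large generic radius $R$. Lemma~\ref{lem_potential} gives $V_0\preceq V\cap B_R$. Replace each $f_i$ by a Taylor polynomial of high order plus a small generic constant. By Sard's theorem, the new equations have independent differentials along their whole zero set $Z$. By Lemmas~\ref{lem_equation} and~\ref{lem_potential}, $Z$ carries every admissible Lagrangian of $F$.

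It remains to lower the degree. If $u$ and $v$ are variables, we may introduce a new variable $t$ and a new equation $t-uv=0$, and then replace a factor $uv$ by $t$ in a monomial of another equation. This changes neither $Z$, nor the independence of the differentials, nor the residue form up to sign. After finitely many such steps all equations have degree at most two.
\end{proof}

\subsection{From quadrics to one cubic}

Fix $p=(p_1,\dots,p_k)$ as in Lemma~\ref{lem_quadrics} and set $r(F)=a+k$.

\begin{proposition}[Proposition~\ref{propA}]\label{prop_cubic}
Let $q$ be a nondegenerate quadratic form on $\C^b$, where $b\ge0$, and put $j=2k+b-1$. For every admissible $K\subset F$ there is a polynomial $C$ of degree at most three in $r(F)$ variables such that
\[
Y=\{C+q=0\}\subset\C^{r(F)}\times\C^b
\]
is smooth and carries $K\times S^j$.
\end{proposition}

\begin{proof}
Take variables $z\in\C^a$, $u,y\in\C^k$ and $w\in\C^b$. For $\varepsilon\in\C$, consider
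\[
Y_\varepsilon=\Big\{\,p(z)=\varepsilon u,\quad \textstyle\sum_i u_iy_i+q(w)=1\,\Big\}.
\]
Choose linear coordinates $\zeta_0,\dots,\zeta_j$ on the $(u,y,w)$-space in which the second equation reads $\sum\zeta_i^2=1$. Then $Y_0$ is the product of $Z$ with this quadric. We use the exhausting function $\psi=|z|^2+|\zeta|^2$.

The real points of the quadric form a Lagrangian sphere $S^j$. It is admissible because $j\ge3$. Since $Z$ carries $K$, a regular sublevel set of $\psi$ in $Y_0$ carries $K\times S^j$. By Lemma~\ref{lem_equation}, so does a Stein domain in $Y_\varepsilon$ for small $\varepsilon\ne0$.

For such $\varepsilon$ we eliminate $u$. This identifies $Y_\varepsilon$ with $\{C+q=0\}$, where
\[
C(z,y)=\varepsilon^{-1}\sum_{i=1}^k y_ip_i(z)-1,
\]
and it preserves the residue form up to a constant. The polynomial $C$ has degree at most three. At a critical point of $C+q$ we have $p(z)=0$ and $w=0$, so the critical value is $-1$. Hence $Y$ is smooth.
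\end{proof}

\section{Monotone Lagrangians from cubic charts}\label{sec_criterion}

In this section $X$ is a Fano manifold of complex dimension $n$, and $A$ is a very ample line bundle such that
\[
\Lambda=K_X^{-1}\otimes A^{-1}
\]
is ample. By adjunction, each smooth $D\in|A|$ is Fano with $K_D^{-1}=\Lambda|_D$.

\begin{definition}\label{def_chart}
A \emph{cubic chart of rank $r$} for $A$ consists of holomorphic coordinates $(x,w)\in\C^r\times\C^{n-r}$ centered at a point $o\in X$, a trivialization of $A$ near $o$, and a nondegenerate quadratic form $q(w)$, subject to the following condition. For every polynomial $C(x)$ of degree at most three, there are sections $\sigma_t\in H^0(X,A)$, $t>0$, such that
\begin{equation}\label{eq_limit}
t^{-6}\sigma_t(t^2x,t^3w)\longrightarrow C(x)+q(w)\qquad\text{as }t\to0,
\end{equation}
uniformly on compact subsets of $\C^n$.
\end{definition}

\begin{theorem}[Theorem~\ref{thmB}]\label{thm_criterion}
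Let $F$ be as in Section~\ref{sec_cubic}, and suppose that $A$ has a cubic chart of rank $r(F)$. For every admissible $K\subset F$, each smooth $D\in|A|$ contains a monotone Lagrangian diffeomorphic to $K\times S^{n-m-1}$, and $X$ contains one diffeomorphic to $K\times S^{n-m-1}\times S^1$.
\end{theorem}

The two assertions are proved in the next two subsections.

\subsection{Lagrangians in the divisor}

Choose a Hermitian metric on $\Lambda$ whose Chern form $\omega_\Lambda$ is K\"ahler. It restricts to a form in the class $c_1(D)$ on each smooth $D\in|A|$. Near $o$, choose a K\"ahler potential $\varphi$ for $\omega_\Lambda$ with a nondegenerate minimum at $o$. Its small sublevel sets are balls contained in the chart. The coordinates and the trivialization of $A$ give a frame $e$ of $\Lambda$ over these balls.

For a map $u$ from the disk to $X$ with boundary in such a ball, let $\kappa(u)\in\Z$ be the first Chern number of $u^*\Lambda$ relative to the frame $e$ along the boundary.

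\begin{proposition}\label{prop_divisor}
Under the hypotheses of Theorem~\ref{thm_criterion}, there are a smooth $D\in|A|$, a ball $B$ as above, and a Lagrangian $L\subset D\cap B$ diffeomorphic to $K\times S^{n-m-1}$, such that
\begin{equation}\label{eq_kappa}
\omega_\Lambda(u)=\kappa(u)\quad\text{and}\quad\mu_L(u)=2\kappa(u)\qquad\text{for all }u\in\pi_2(D,L).
\end{equation}
In particular, $L$ is monotone in $D$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop_cubic} to the form $q$ of the chart. Here $b=n-a-k$, so $j=n-m-1$. We get a polynomial $C$ and a Stein domain $W\subset\{C+q=0\}$, for the function $|x|^2+|w|^2$, which carries $K\times S^j$.

Take sections $\sigma_t$ as in \eqref{eq_limit}. By Bertini's theorem, we can perturb them by $o(t^6)$ so that each $D_t=\{\sigma_t=0\}$ is smooth. Apply Lemma~\ref{lem_equation} in the rescaled coordinates. For small $t$ it gives a Stein domain $W_t\subset D_t$ with $W\preceq W_t$. In the original coordinates, $W_t$ is a Stein domain for $t^{-4}|x|^2+t^{-6}|w|^2$, and it shrinks to $o$ as $t\to0$. The rescaling multiplies the residue form by a constant.

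Fix a small $t$ and put $D=D_t$. Choose a ball $B=\{\varphi\le c\}$ containing $W_t$ in its interior, with $c$ a regular value of $\varphi|_D$. By Lemma~\ref{lem_potential}, $W_t\preceq(D\cap B,\varphi)$. Hence $D\cap B$ contains a Lagrangian $L\cong K\times S^j$ for $\omega_\Lambda$, which is exact for $-d^c\varphi$ and has Maslov class zero for the residue form.

In the frame $e$, the Chern connection gives a primitive $\lambda$ of $\omega_\Lambda$ on $B$, and
\[
\omega_\Lambda(u)=\kappa(u)+\int_{\partial u}\lambda .
\]
Any two primitives on the ball differ by an exact form, so the integral vanishes. Under adjunction, $e|_D$ is the inverse of the residue form. Therefore $\mu_L(u)-2\kappa(u)$ is the value of the Maslov class of $L$ on $\partial u$, which is zero. This proves \eqref{eq_kappa}.
\end{proof}

\subsection{Lagrangians in the ambient manifold}

The following is a version of Biran's circle bundle construction \cite{Bir}. We include a proof because $D$ need not be proportional to $-K_X$.

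\begin{proposition}\label{prop_circle}
Let $D\in|A|$ be smooth and let $L\subset D$ be a monotone Lagrangian on which $A$ is topologically trivial. Then $X$ contains a monotone Lagrangian diffeomorphic to $L\times S^1$.
\end{proposition}

\begin{proof}
Choose a rational $\eta>0$ such that $-K_X-(1+\eta)D$ is ample. Let $\mathcal X$ be the blow-up of $X\times\CP^1$ along $D\times\{0\}$. The fiber over $0$ is the union of a copy of $X$ and the exceptional divisor $E=\mathbb P(A|_D\oplus\mathcal O)$. These meet along a section $D_\infty$ of $E\to D$. Let $D_0$ be the section cut out by the strict transform of $D\times\CP^1$.

Consider the class $c_1(X)-(1+\eta)E$ on $\mathcal X$. On the copy of $X$ over $0$ it restricts to $-K_X-(1+\eta)D$. It has degree $1+\eta$ on the fibers of $E$, and its restrictions to $D_0$ and $D_\infty$ are the ample classes
\[
-K_X|_D\qquad\text{and}\qquad(-K_X-(1+\eta)D)|_D .
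\]
So it is ample on every fiber of $\mathcal X\to\CP^1$. After adding a large multiple of the fiber class, we can represent it by a K\"ahler form invariant under the rotation of $\CP^1$.

This circle action rotates the fibers of $E$ and fixes $D_0$ and $D_\infty$. Let $S\subset E$ be the level set of its moment map which bounds fiber disks of area $1$ around $D_0$, and let $\Delta$ be the union of these disks. By the Duistermaat--Heckman theorem, the class of the reduced form varies linearly between the two classes displayed above. Hence $S/S^1$ is $D$ with a K\"ahler form in the class $(-K_X-D)|_D=c_1(D)$. By Moser's theorem, we may regard $L$ as a monotone Lagrangian in $S/S^1$. Its preimage $\widetilde L\subset S$ is a Lagrangian in $E$, diffeomorphic to $L\times S^1$.

The compact set $\Delta$ avoids $D_\infty$, so $\mathcal X\to\CP^1$ is a submersion along it. Symplectic parallel transport embeds a neighborhood of $\Delta$ in $E$ into a nearby fiber. That fiber is $X$ with a K\"ahler form in $c_1(X)$. We thus regard $\Delta$ and $\widetilde L$ as subsets of $X$.

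The homomorphism $\mu_{\widetilde L}-2\omega$ vanishes on spherical classes. It therefore suffices to show that it vanishes on some disks whose boundaries generate $\pi_1(\widetilde L)$. A fiber disk has area $1$ and Maslov index $2$. Every loop in $L$ bounds a disk $u$ in $D$, and $u$ lifts to a disk $\widetilde u$ in $S$ with boundary on $\widetilde L$. Along $S$, the tangent bundle of $E$ is the pullback of $TD$ plus a trivial line. Correspondingly, $T\widetilde L$ is the pullback of $TL$ plus a constant real line. So $\widetilde u$ has the same area and Maslov index as $u$. These lifts and the fiber disk suffice, and $\widetilde L$ is monotone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_criterion}]
The first assertion follows from Proposition~\ref{prop_divisor}, since all smooth members of $|A|$ are symplectomorphic. The Lagrangian constructed there lies in a ball, on which $A$ is trivial. So Proposition~\ref{prop_circle} gives the second assertion.
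\end{proof}

\section{Cubic charts on flag manifolds and hypersurfaces}\label{sec_flag}

We now apply the criterion. The proof of Theorem~\ref{thmD} has three steps.
\begin{enumerate}
\item We construct cubic charts on flag manifolds from matrix coefficients of fundamental representations, see Proposition~\ref{prop_flag}.
\item We deduce that all admissible Lagrangians of a given Weinstein domain appear in large flag manifolds and hypersurfaces, see Theorem~\ref{thm_universal}.
\item We construct a domain realizing all groups with $g$ generators and $s$ relators. This is postponed to Section~\ref{sec_doubles}.
\end{enumerate}

\subsection{Flag manifolds}

Let $G$ be simple, and without loss of generality simply connected. Let $\alpha_i$, $i\in I$, be its simple roots and $\varpi_i$ its fundamental weights. Let $\Phi_L^+$ be the set of positive roots of the Levi factor of $P$. Let $J\subset I$ be the nonempty set of indices $i$ with $\alpha_i\notin\Phi_L^+$, and let $\Phi_P$ be the set of positive roots whose support meets $J$. For $i\in J$, write $\mathcal L_i$ for the line bundle on $X=G/P$ associated with $\varpi_i$. Then
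\begin{equation}\label{eq_ci}
K_X^{-1}=\bigotimes_{i\in J}\mathcal L_i^{\otimes c_i},\qquad
c_i=2-\sum_{\beta\in\Phi_L^+}\langle\beta,\alpha_i^\vee\rangle ,
\end{equation}
where each pairing in the sum is non-positive. We take
\[
A=\bigotimes_{i\in J}\mathcal L_i^{\otimes(c_i-1)} .
\]
Both $A$ and $K_X^{-1}\otimes A^{-1}=\bigotimes_{i\in J}\mathcal L_i$ are very ample.

We call each of the $\sum_{i\in J}(c_i-1)$ tensor factors of $A$ a \emph{slot}. A slot $\mathcal L_i$ is \emph{available} to $\alpha\in\Phi_P$ if $i$ lies in the support of $\alpha$.

\begin{lemma}\label{lem_slots}
Suppose that $|I|\ge5$.
\begin{enumerate}
\item At least $|I|-2$ roots in $\Phi_P$ have three or more available slots.
\item To any two distinct roots in $\Phi_P$ one can assign distinct available slots.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Pick $i\in J$. The Dynkin diagram is a tree with at least five nodes and valence at most three, so it contains a path $i,j,k$ starting at $i$. We claim that these three nodes contribute at least three slots. This is clear if $j,k\in J$. Otherwise we use \eqref{eq_ci}. If $j\in J$ and $k\notin J$, then $c_j\ge3$. If $j\notin J$ and $k\in J$, then $c_i\ge3$. If $j,k\notin J$, then the roots $\alpha_j$ and $\alpha_j+\alpha_k$ give $c_i\ge4$. The claim follows in each case.

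Adding one node at a time, we get $|I|-2$ connected subsets of $I$ containing the path. The sum of the simple roots over each of them is a root with the required property.

(2) The assertion can fail only if both roots have a single available slot and it is the same slot $\mathcal L_i$. Then $c_i=2$, so all neighbors of $i$ lie in $J$. The support of a root is connected, so both roots have support $\{i\}$. Hence both equal $\alpha_i$, a contradiction.
\end{proof}

\begin{proposition}\label{prop_flag}
If $|I|\ge\max(5,r+2)$, then $A$ has a cubic chart of rank $r$.
\end{proposition}

\begin{proof}
Let $f_\alpha$ be a root vector of weight $-\alpha$. We use the coordinates $(z_\alpha)_{\alpha\in\Phi_P}$ on the big cell given by $\exp(\sum z_\alpha f_\alpha)P$. Let $v_i$ be a highest weight vector of the fundamental representation $V(\varpi_i)$. In the standard trivialization over the big cell, the sections of $\mathcal L_i$ are the functions
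\[
\xi\Big(\exp\big(\textstyle\sum z_\alpha f_\alpha\big)v_i\Big),\qquad\xi\in V(\varpi_i)^* .
\]
The constant function $1$ is among them. If $i$ lies in the support of $\alpha$, then $f_\alpha v_i\ne0$. A suitable weight vector $\xi$ then gives a section of the form $z_\alpha+O(|z|^2)$. Consequently, whenever roots $\beta_1,\dots,\beta_l$, not necessarily distinct, can be assigned distinct available slots, $A$ has a section of the form
\begin{equation}\label{eq_product}
\prod_{h=1}^l\big(z_{\beta_h}+O(|z|^2)\big).
\end{equation}

By Lemma~\ref{lem_slots}(1), we can choose $r$ roots with at least three available slots each. Call their coordinates $x_1,\dots,x_r$, and call the others $w_1,\dots,w_b$. Since $\dim X\ge|I|\ge r+2$, we have $b\ge2$. So the form $q=\sum_{h<l}w_hw_l$ is nondegenerate. For each monomial $x^\nu$ of degree $|\nu|\le3$, let $\sigma_\nu$ be the corresponding section \eqref{eq_product}. For $h<l$, let $\sigma_{hl}$ be the one corresponding to $w_hw_l$, which exists by Lemma~\ref{lem_slots}(2).

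Give the $x$-variables weight $2$ and the $w$-variables weight $3$. Every term of $O(|z|^2)$ has weight at least $4$. Hence all terms of $\sigma_\nu-x^\nu$ have weight greater than $2|\nu|$, and all terms of $\sigma_{hl}-w_hw_l$ have weight at least $7$. For $C=\sum C_\nu x^\nu$, the sections
\[
\sigma_t=\sum_\nu C_\nu\,t^{6-2|\nu|}\sigma_\nu+\sum_{h<l}\sigma_{hl}
\]
therefore satisfy \eqref{eq_limit}.
\end{proof}

\subsection{Universality}

\begin{theorem}\label{thm_universal}
Let $F$ be a graded Weinstein domain of dimension $2m$ with stably trivial tangent bundle, and put $N=r(F)+5$. The following hold for every admissible $K\subset F$.
\begin{enumerate}
\item If $G$ is simple of rank at least $N$, then $G/P$ contains a monotone Lagrangian diffeomorphic to $K\times S^{n-m-1}\times S^1$, where $n=\dim_\C G/P$.
\item If $n\ge N$ and $3\le d\le n+1$, then every smooth hypersurface of degree $d$ in $\CP^{n+1}$ contains a monotone Lagrangian $L$ diffeomorphic to $K\times S^{n-m}$. If $d\le n/2+1$, then $HF(L,L;\Z/2)\cong H^*(L;\Z/2)$.
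\end{enumerate}
All the spheres that occur, other than the circle in \textup{(1)}, have dimension at least three.
\end{theorem}

\begin{proof}
Part (1) follows from Proposition~\ref{prop_flag} and Theorem~\ref{thm_criterion}. The dimension of the sphere is $j\ge3$, by the proof of Proposition~\ref{prop_cubic}.

For (2), take $X=\CP^{n+1}$ and $A=\mathcal O(d)$, so that $\Lambda=\mathcal O(n+2-d)$ is ample. In affine coordinates $(x,w)$, the polynomials $\sigma_t=t^6C(x/t^2)+\sum w_h^2$ have degree at most three. So they are sections of $A$, and they give a cubic chart of rank $r(F)$. Theorem~\ref{thm_criterion} yields $L$.

On the ball $B$, the frame $e$ is homotopic to a power of a frame of $\mathcal O(1)$. So $\kappa$ is divisible by $n+2-d$. By \eqref{eq_kappa}, the minimal Maslov number of $L$ is at least $2(n+2-d)$. This is at least $n+2$ when $d\le n/2+1$. Finally, a closed monotone Lagrangian of dimension $n$ with minimal Maslov number at least $n+2$ has Floer cohomology $H^*(L;\Z/2)$, by Oh's theorem \cite{Oh}.
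\end{proof}

For example, one may take the disk cotangent bundle of any closed orientable manifold $K$ with $TK\otimes\C$ stably trivial. Our main theorem uses the domain of Proposition~\ref{prop_groups} below.

\begin{theorem}[Theorem~\ref{thmD}]\label{thm_main}
For all $g,s\ge1$ there is $N$ such that, for every group $\Gamma$ with $g$ generators and $s$ relators, the flag manifolds in Theorem~\ref{thm_universal}(1) contain a monotone Lagrangian with fundamental group $\Gamma\times\Z$, and the hypersurfaces in Theorem~\ref{thm_universal}(2) contain one with fundamental group $\Gamma$. The latter satisfies $HF(L,L;\Z/2)\cong H^*(L;\Z/2)$ when $d\le n/2+1$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm_universal} to the domain $F$ of Proposition~\ref{prop_groups}. It depends only on $g$ and $s$, and hence so does $N$. The spheres of dimension at least three do not affect the fundamental group.
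\end{proof}

\begin{corollary}\label{cor_undecidable}
There is an integer $N_0$ with the following properties.
\begin{enumerate}
\item Fix $G/P$ with $G$ simple of rank at least $N_0$. No algorithm decides, from a triangulation of a manifold known to be a monotone Lagrangian in $G/P$, whether its fundamental group is infinite cyclic.
\item Fix a smooth cubic hypersurface of dimension at least $N_0$. No algorithm decides, from a triangulation of a manifold known to be a non-displaceable monotone Lagrangian in it, whether that manifold is simply connected.
\end{enumerate}
\end{corollary}

\begin{proof}
Fix a finitely presented group with unsolvable word problem. The Adian--Rabin construction associates with each word $v$ a presentation of a group $\Gamma_v$ which is trivial if and only if $v=1$, see \cite{Mil}. The numbers $g$ and $s$ of generators and relators do not depend on $v$. Take $N_0=N(g,s)$. The manifold $K$ with fundamental group $\Gamma_v$ constructed in Section~\ref{sec_doubles} is glued from two fixed pieces by an explicit word in finitely many fixed diffeomorphisms. So a triangulation of it, and of its products with spheres, can be computed from $v$. An algorithm as in (1) or (2) would then solve the word problem.
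\end{proof}

\section{A Weinstein domain containing all twisted doubles}\label{sec_doubles}

It remains to prove Proposition~\ref{propC}. We first place an infinite family of twisted doubles in one domain.

\begin{proposition}\label{prop_doubles}
Let $H$ be a compact connected stably parallelizable $m$-manifold with connected boundary $Q$. Suppose that the complexification map $[Q,O]\to[Q,U]$ to the stable unitary group is trivial. Let $\phi_1,\dots,\phi_\ell$ be diffeomorphisms of $Q$. Then there is a graded Weinstein domain $F$ of dimension $2m$, with stably trivial tangent bundle, which carries $H\cup_\phi H$ for every $\phi$ in the group generated by the $\phi_i$.
\end{proposition}

\begin{proof}
\emph{The domain.} Let $\Sigma_0$ be a compact oriented surface with boundary whose fundamental group is free of rank $\ell$. Let $\Sigma$ be obtained from it by removing an open disk. Choose a point $z_0\in\partial\Sigma_0$ and a point $z_1$ on the new boundary circle. Send the free generators of $\pi_1(\Sigma_0)$ to the $\phi_i$. This defines a flat $Q$-bundle over $\Sigma_0$, and we let $\mathcal Q$ be its restriction to $\Sigma$. Taking cotangent lifts gives a flat $T^*Q$-bundle $\mathcal E\to\Sigma$ with zero section $\mathcal Q$.

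Choose a Weinstein structure on $\Sigma$ with Liouville form $\lambda_\Sigma$, Liouville field $Z_\Sigma$ and Lyapunov function $h$, where $\Sigma=\{h\le c\}$. The form $\lambda_\Sigma+\lambda_{\rm can}$ is well defined on $\mathcal E$, and its Liouville field is $Z=Z_\Sigma+p\,\partial_p$. Choose a fiberwise metric which is parallel near the zeros of $Z_\Sigma$, and put $\Psi=h+e^{Mh}|p|^2$. Away from those zeros, $Z_\Sigma h$ is bounded below by a positive constant. Hence, for large $M$,
\[
Z\Psi\ge Z_\Sigma h+e^{Mh}|p|^2 .
\]
So $\{\Psi\le c\}$ is a Liouville domain containing $\mathcal Q$. Its Lyapunov function $\Psi$ is Morse--Bott, with one critical copy of $Q$ over each zero of $Z_\Sigma$.

The fibers of $\mathcal Q$ over $z_0$ and $z_1$ are Legendrian in the boundary. Along each of them, attach the cotangent cobordism of a copy of $H$, as in \cite{EGL}. Call these copies $H_0$ and $H_1$, and call the result $F$. Each $H_i$ is Lagrangian, the Liouville form vanishes on it, and it continues the Liouville trajectories through its boundary. The usual perturbation near the critical copies of $Q$ makes $F$ Weinstein. By Lemma~\ref{lem_family}, we may work with the unperturbed form.

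\emph{The trivialization.} The domain $F$ retracts onto $\mathcal Q\cup H_0\cup H_1$. Over $H_i$ we have $TF=TH_i\otimes\C$. Over $\mathcal Q$, the bundle $TF$ is the sum of the trivial complex line bundle $T\Sigma$ and the complexified vertical tangent bundle.

By hypothesis, any two real stable framings of $Q$ have homotopic complexifications. The resulting class is therefore preserved by each $\phi_i$. Since $\Sigma$ retracts onto a graph, it extends to a stable trivialization over $\mathcal Q$. For the same reason, this trivialization extends over each $H_i$ as the complexification of a real stable framing. We grade $F$ by the stable trivialization so obtained. The Maslov class of each $H_i$ then vanishes.

\emph{The Lagrangians.} Every homotopy class of paths from $z_0$ to $z_1$ in $\Sigma_0$ contains a properly embedded arc in $\Sigma$. Indeed, start with one such arc and push the removed disk around an arbitrary loop in $\Sigma_0$. By isotopy extension, we get a diffeomorphism of $\Sigma$, fixing its boundary, which changes the class of the arc by that loop.

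Identify the two end fibers with $Q$ using the initial arc. Then every $\phi$ in our group is the holonomy along some embedded arc $\gamma\subset\Sigma$. We may assume that $\gamma$ follows $Z_\Sigma$ near its ends. Since the bundle is flat,
\[
K=H_0\cup\mathcal Q|_\gamma\cup H_1
\]
is a closed embedded Lagrangian in $F$. It is diffeomorphic to $H\cup_\phi H$.

Since $Q$ is connected, the Mayer--Vietoris sequence shows that the restriction map $H^1(K)\to H^1(H_0)\oplus H^1(H_1)$ is injective, with integer or real coefficients. The Liouville class and the Maslov class of $K$ both vanish on $H_0$ and $H_1$. Hence both are zero, and $K$ is admissible.
\end{proof}

\begin{proposition}[Proposition~\ref{propC}]\label{prop_groups}
For all $g,s\ge1$ there is a graded Weinstein domain of dimension $12$, with stably trivial tangent bundle, in which every group
\[
\Gamma=\langle x_1,\dots,x_g\mid R_1,\dots,R_s\rangle
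\]
is the fundamental group of an admissible Lagrangian.
\end{proposition}

\begin{proof}
Let $H$ be the boundary connected sum of $g$ copies of $S^1\times D^5$ and $s$ copies of $D^2\times S^4$. It is stably parallelizable, and its boundary is
\[
Q=\#^{g+s}(S^1\times S^4).
\]
The group $\pi_1(Q)$ is free on generators $x_1,\dots,x_g,t_1,\dots,t_s$. The map $\pi_1(Q)\to\pi_1(H)$ is surjective, and its kernel is normally generated by the $t_i$.

The manifold $Q$ has cells only in dimensions $0,1,4,5$. Since $\pi_0(O)=\pi_1(O)=\Z/2$ and $\pi_4(O)=\pi_5(O)=0$, the group $[Q,O]$ is finite. Since $H^*(Q;\Z)$ is torsion-free, so is $[Q,U]=K^{-1}(Q)$. Hence the complexification map is trivial.

The manifold $Q$ also bounds a $1$-handlebody with $g+s$ handles. Sliding one handle over another gives a based diffeomorphism $\phi_{ia}$ of $Q$ which sends $t_i$ to $t_ix_a$ and fixes the other generators. Apply Proposition~\ref{prop_doubles} to these $gs$ diffeomorphisms. The resulting domain depends only on $g$ and $s$.

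Given the words $R_1,\dots,R_s$, a product of the $\phi_{ia}^{\pm1}$ gives a diffeomorphism $\phi$ with $\phi_*(x_a)=x_a$ and $\phi_*(t_i)=t_iR_i$. By van Kampen's theorem,
\[
\pi_1(H\cup_\phi H)=\langle x_a,t_i\mid t_i,\ t_iR_i\rangle=\Gamma .\qedhere
\]
\end{proof}

\begin{thebibliography}{CKKP}

\bibitem[ALP]{ALP} M. Audin, F. Lalonde and L. Polterovich, \emph{Symplectic rigidity: Lagrangian submanifolds}, in Holomorphic curves in symplectic geometry, Progr. Math. 117, Birkh\"auser, 1994.

\bibitem[Aur]{Aur} D. Auroux, \emph{Infinitely many monotone Lagrangian tori in $\R^6$}, Invent. Math. 201 (2015), 909--924.

\bibitem[BCW]{BCW} H. Bass, E. Connell and D. Wright, \emph{The Jacobian conjecture: reduction of degree and formal expansion of the inverse}, Bull. Amer. Math. Soc. 7 (1982).

\bibitem[Bir]{Bir} P. Biran, \emph{Lagrangian non-intersections}, Geom. Funct. Anal. 16 (2006).

\bibitem[BC]{BC} P. Biran and K. Cieliebak, \emph{Symplectic topology on subcritical manifolds}, Comment. Math. Helv. 76 (2001).

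\bibitem[CKKP]{CKKP} Y. Cho, M. Kim, Y. Kim and E. Park, \emph{Cluster algebras and monotone Lagrangian tori}, arXiv:2401.00252.

\bibitem[CE]{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. 59, 2012.

\bibitem[Dam]{Dam} M. Damian, \emph{On the topology of monotone Lagrangian submanifolds}, arXiv:1206.2676.

\bibitem[EGL]{EGL} Y. Eliashberg, S. Ganatra and O. Lazarev, \emph{Flexible Lagrangians}, arXiv:1510.01287.

\bibitem[EK]{EK} J. D. Evans and J. K\k{e}dra, \emph{Remarks on monotone Lagrangians in $\C^n$}, arXiv:1110.0927.

\bibitem[For]{For} F. Forstneri\v{c}, \emph{Stein manifolds and holomorphic mappings}, second edition, Springer, 2017.

\bibitem[Kea]{Kea} A. Keating, \emph{Families of monotone Lagrangians in Brieskorn--Pham hypersurfaces}, arXiv:2002.00286.

\bibitem[KS]{KS} M. Konstantinov and J. Smith, \emph{Monotone Lagrangians in $\CP^n$ of minimal Maslov number $n+1$}, arXiv:1810.00833.

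\bibitem[Laz]{Laz} O. Lazarev, \emph{Maximal contact and symplectic structures}, arXiv:1810.11728.

\bibitem[Mil]{Mil} C. F. Miller III, \emph{Decision problems for groups: survey and reflections}, in Algorithms and classification in combinatorial group theory, Springer, 1992.

\bibitem[OU]{OU} J. Oakley and M. Usher, \emph{On certain Lagrangian submanifolds of $S^2\times S^2$ and $\CP^n$}, arXiv:1311.5152.

\bibitem[Oga]{Oga} V. Oganesyan, \emph{Zoo of monotone Lagrangians in $\CP^n$}, arXiv:2110.11326.

\bibitem[Oh]{Oh} Y.-G. Oh, \emph{Floer cohomology, spectral sequences, and the Maslov class of Lagrangian embeddings}, Int. Math. Res. Not. (1996), no. 7.

\bibitem[Orl]{Orl} D. Orlov, \emph{Triangulated categories of singularities and equivalences between Landau--Ginzburg models}, Sb. Math. 197 (2006).

\bibitem[Sei]{Sei} P. Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France 128 (2000).

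\bibitem[Via]{Via} R. Vianna, \emph{Infinitely many exotic monotone Lagrangian tori in $\CP^2$}, J. Topol. 9 (2016).

\bibitem[P1]{QL} \emph{An open-string quantum Lefschetz formula: monotone case}, preprint, arXiv:2612.15246.

\bibitem[P2]{Tori} \emph{Lagrangian tori in the complex projective plane}, preprint, arXiv:2612.22754.

\end{thebibliography}

\end{document}
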